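\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exit times and continuity of Lyapunov exponents]
{Exit times and the continuity of Lyapunov exponents of random matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}

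\begin{abstract}
We give a short, self-contained proof of a theorem of Avila, Eskin and Viana:
in every dimension, the Lyapunov exponents of a compactly supported
distribution on $\GL(d)$ are continuous under weak$^*$ convergence of the
distribution together with Hausdorff convergence of its support. The main step
is a second moment argument, which bounds the time that a randomly moving
subspace takes to get away from the slow invariant subspace.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s_intro}

\subsection*{Lyapunov exponents}
The singular values of a product $g_n\cdots g_1$ of independent, identically
distributed invertible matrices grow at definite exponential rates
$\lambda_1\ge\dots\ge\lambda_d$, the \emph{Lyapunov exponents}. Their theory
was founded in the 1960s by Furstenberg and Kesten~\cite{FK60},
Furstenberg~\cite{Fur63} and Oseledets~\cite{Ose68}. Since the exponents are
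defined by a limit, it is not evident how they respond to a small change in the
distribution of the factors.

\subsection*{Continuity theorem}
Avila, Eskin and Viana~\cite{AEV} showed that the response is continuous, with
no irreducibility assumption. Our purpose is to give a much shorter proof of
their theorem. For finitely many matrices it reads as follows; the full
statement is Theorem~\ref{t_B} below.

\begin{main}[Avila, Eskin, Viana]\label{t_A}
The Lyapunov exponents of the distribution
$p_1\delta_{A_1}+\dots+p_l\delta_{A_l}$ are jointly continuous in the matrices
$A_i\in\GL(d,\RR)$ and the probability weights $p_i>0$.
\end{main}

The irreducible case goes back to Furstenberg and Kifer~\cite{FK83} and
Hennion~\cite{Hen84}, and an example of Kifer~\cite{Ki82} shows that the
weights cannot be allowed to vanish. Dimension two was settled by Bocker and
Viana~\cite{BoV17}. That case has a second proof in \cite[Chapter~10]{LLE},
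and has been carried beyond independent products in \cite{MaV15,BBB18}. In
arbitrary dimension we know of no earlier proof other than the one
in~\cite{AEV}.

The only obstacle to continuity, isolated in~\cite{FK83}, is an invariant
subspace $E$ on which the growth rate is less than $\lambda_1$. The largest one
is called the \emph{equator} in~\cite{AEV}. On average, it repels the random
walk on projective space. After a perturbation, the repulsion is only known to
persist down to some tiny distance from $E$. Orbits seldom come that close, but
those that do may stay for an extremely long time. One has to show that these
visits take up a small fraction of the time.

\subsection*{Exit times}
We estimate the expected time $T$ that an $r$-dimensional subspace $U$, started
outside the uncontrolled zone, needs to leave a fixed neighborhood of $E$. The
argument is a descending induction on $r$, in three moves.
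\begin{enumerate}
\item Suppose that $(r+1)$-dimensional subspaces spend little time very near
$E$. Then two well separated $r$-dimensional subspaces, moved by the same
matrices, drift apart for as long as both are near $E$. So \emph{one of the
two} leaves soon.
\item Release a fresh copy of $U$ at every instant, and move all the copies by
the same matrices. The number $N$ of copies that have not yet left has mean
$T$. By (1), the mean number of pairs of such copies is at most $CT$. Hence
$T^2\le\EE N^2\le CT$, and so $T\le C$.
\item Deep excursions towards $E$ are improbable and, by (2), not long on
average. So $r$-dimensional subspaces spend little time very near $E$.
\end{enumerate}

The geometry in (1) comes from the earlier proofs. The separation of two orbits
near a repeller underlies both \cite[Chapter~10]{LLE} and~\cite{AEV}. From
\cite[Sections~7, 12 and~13]{AEV} we take the idea of an induction over
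Grassmannians in which a line of one subspace is added to the other, and of
watching the angle between that sum and $E$. The distance $D_b$ in
Section~\ref{ss_separation} is a simplified relative of the stabilized vertical
projection defined there. Our drift estimates are of a standard kind (see
Hajek~\cite{Haj82}), and so is the use of $(\EE N)^2\le\EE N^2$ for a count of
events (see Chung and Erd\H os~\cite{CE52}).

What is new is move (2), and the formulation in terms of stopping times that
lets the induction close. In~\cite{AEV} the passage from two orbits to one is
made through Margulis functions for localized Markov operators. These have to
be cut off, the operators have to be recoupled and spread out over flag
varieties, and each stage of the induction produces a new operator. Here none
of those constructions is needed, because the random walk is never modified.
Nor do we use large deviations, the Oseledets theorem, or approximation by
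Zariski-dense distributions.

\subsection*{Quantitative regularity}
H\"older continuity of $\lambda_1$ was proved by Le Page~\cite{LP89} under
strong irreducibility and contraction, and pointwise moduli of continuity in
dimension two by Tall and Viana~\cite{TV20}. In higher dimension, Liu and
Viana~\cite{LV26} treat semisimple distributions whose exponents all coincide.
When $\lambda_1$ is simple, pointwise H\"older continuity has been obtained by
Barreto, S\'anchez, Tall and Viana~\cite{BSTV26} for $\dim E\le1$, by adapting
the recoupling technique, and by Barrientos~\cite{Bar26} in general, using the
main theorem and the localized induction of~\cite{AEV}. We do not pursue moduli
of continuity. However, our proof gives a power bound for stationary mass near
an equator of any dimension (Remark~\ref{r_mass}), which is the type of
estimate used in \cite{TV20,BSTV26}.

\section{Statement of the theorem}\label{s_statement}

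Let $G=\GL(d,\RR)$ and let $\cP_c(G)$ be the set of compactly supported
probability measures on $G$. We give it the metrizable topology in which
$\nu_k\to\nu$ means that the measures converge in the weak$^*$ sense and their
supports converge in the Hausdorff sense.

Given $\nu\in\cP_c(G)$, let $g_1,g_2,\dots$ be independent with law $\nu$. Put
$L_n=g_n\cdots g_1$ and $L_0=\mathrm{id}$, and call $\nu^{(n)}$ the law of
$L_n$. The symbol $\|\cdot\|$ denotes the Euclidean norm and the associated
operator norm. By subadditivity and~\cite{FK60},
\begin{equation}\label{e_lambda}
\lambda_1(\nu)=\lim_n\frac1n\EE\log\|L_n\|=\inf_n\frac1n\EE\log\|L_n\|,
\end{equation}
and $\frac1n\log\|L_n\|\to\lambda_1(\nu)$ almost surely. The other exponents
are determined by
$\lambda_1(\nu)+\dots+\lambda_j(\nu)=\lambda_1(\Lambda^j\nu)$, where
$\Lambda^j\nu$ is the image of $\nu$ under the $j$th exterior power.

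\begin{main}[Avila, Eskin, Viana]\label{t_B}
For every $d\ge1$ and $1\le j\le d$, the exponent $\lambda_j$ is a continuous
function on $\cP_c(G)$.
\end{main}

This contains Theorem~\ref{t_A}. It also contains the complex case, since the
inclusion $\GL(d,\CC)\subset\GL(2d,\RR)$ just repeats each exponent twice.

The map $\nu\mapsto\Lambda^j\nu$ is continuous, so it is enough to treat $j=1$.
The maps $\nu\mapsto\nu^{(n)}$ and $\nu\mapsto\EE\log\|L_n\|$ are continuous as
well, so $\lambda_1$ is upper semicontinuous by~\eqref{e_lambda}. Thus we fix a
sequence $\nu_k\to\nu$ in $\cP_c(G)$, and our task is to prove that
\begin{equation}\label{e_goal}
\liminf_k\lambda_1(\nu_k)\ge\lambda_1(\nu).
\end{equation}

Section~\ref{s_equator} recalls the equator, and Section~\ref{s_repulsion}
collects estimates for a single step of the perturbed walk. In
Section~\ref{s_reduction} we state the inductive result,
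Theorem~\ref{t_ind}, and deduce~\eqref{e_goal} from it. The induction is
carried out in Section~\ref{s_step}.

\section{The equator}\label{s_equator}

A subspace is \emph{invariant} if it is preserved by every $g\in\supp\nu$. If
$F$ is an invariant subspace, or a quotient of two such, let $\lambda(F)$ be
the top exponent of the action induced on $F$, with $\lambda(\{0\})=-\infty$.

Let $E$ be an invariant subspace of maximal dimension among those with
$\lambda(E)<\lambda_1(\nu)$. Then $E\ne\RR^d$, and we allow $E=\{0\}$. Let
$\pi$ be the orthogonal projection onto $E^\perp$. The next lemma is
essentially due to Furstenberg and Kifer~\cite{FK83} and
Hennion~\cite{Hen84}; we include the proof.

\begin{lemma}\label{l_FK}
We have
\[
\liminf_n\ \inf_{v\notin E}\ \frac1n\EE\log\frac{\|\pi L_nv\|}{\|\pi v\|}
\ge\lambda_1(\nu).
\]
\end{lemma}

\begin{proof}
First, if $E'\supset E$ is invariant then
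$\lambda(E')\le\max\{\lambda(E),\lambda(E'/E)\}$. Indeed, the action on $E'$ is
block triangular. A conjugation multiplies the off-diagonal block by any given
$s>0$ without changing the exponent. Let $s\to0$ and use upper semicontinuity.
By the maximality of $E$, it follows that every non-zero invariant subspace $F$
of $Q=\RR^d/E$ has $\lambda(F)\ge\lambda_1(\nu)$.

We now work in $Q$, where the class of $v$ has norm $\|\pi v\|$. The function
$\varphi(u)=\int\log(\|gu\|/\|u\|)\,d\nu(g)$ is continuous on the projective
space of $Q$. If the lemma fails, there are $c<\lambda_1(\nu)$, $n_i\to\infty$
and non-zero $u_i\in Q$ with
\[
\frac1{n_i}\sum_{j=0}^{n_i-1}\EE\varphi(L_ju_i)
=\frac1{n_i}\EE\log\frac{\|L_{n_i}u_i\|}{\|u_i\|}\le c.
\]
Average the laws of the directions of $L_ju_i$ over $0\le j<n_i$. Any weak$^*$
accumulation point $\eta$ of these averages is $\nu$-stationary, and
$\int\varphi\,d\eta\le c$. Passing to an ergodic component, we may suppose that
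$\nu^\NN\times\eta$ is ergodic for the map
$((g_n)_n,u)\mapsto((g_{n+1})_n,g_1u)$; see \cite[Proposition~5.13 and
Theorem~5.14]{LLE}. By Birkhoff's theorem, the subspace
\[
F=\Big\{u\in Q:\ \limsup_n\frac1n\log\|L_nu\|\le c\ \text{ almost surely}\Big\}
\]
is non-zero. If $u\in F$ then $gu\in F$ for $\nu$-almost every $g$, by Fubini's
theorem. Considering a basis of $F$, we see that $F$ is invariant and that
$\lambda(F)\le c$. This contradicts the first paragraph.
\end{proof}

\section{Repulsion from the equator}\label{s_repulsion}

Define the \emph{height} of a non-zero vector and of a subspace by
\[
h(v)=\frac{\|\pi v\|}{\|v\|},\qquad h(W)=\max_{0\ne v\in W}h(v),
\qquad h(\{0\})=0.
\]
Heights lie in $[0,1]$. We also use the family of norms
\[
|v|_b=\max\{\|\pi v\|,\ b\|v\|\},\qquad 0<b\le1.
\]
Note that $|v|_b\le|v|_1=\|v\|$.

\subsection{The perturbed walk}
The next proposition contains everything we need to know about the $\nu_k$. It
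is important that $M$ and $\rho$ do not depend on $\vep$.

\begin{proposition}\label{p_R}
Let $\lambda(E)<\gamma<\lambda_1(\nu)$, let $m\in\NN$ be large enough, and put
$\Gamma=m\gamma$. There are $M\ge3$ and $\rho\in(0,1)$ such that, for any given
$\vep\in(0,1)$, the measure $\mu=\nu_k^{(m)}$ has the following properties for
all large $k$:
\begin{itemize}
\item[(R1)] $|g^{\pm1}v|_b\le M|v|_b$ for all $g\in\supp\mu$, $v\in\RR^d$ and
$b\in[\vep,1]$;
\item[(R2)] $\displaystyle\int\log\frac{\|\pi gv\|}{\|\pi v\|}\,d\mu(g)\ge\Gamma$
whenever $h(v)\ge\vep$;
\item[(R3)] $\displaystyle\int\log\frac{\|gv\|}{\|v\|}\,d\mu(g)\le\Gamma-3$
whenever $h(v)\le\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider first the two integrals with $\nu^{(m)}$ in place of $\mu$. For large
$m$, the one in (R2) is at least $\Gamma+1$ for every $v\notin E$, by
Lemma~\ref{l_FK}. The one in (R3) is at most $\Gamma-5$ for every non-zero
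$v\in E$, because $\lambda(E)<\gamma$. By compactness, it is at most $\Gamma-4$
on $\{h\le\rho\}$ for some $\rho\in(0,1)$. Choose $M\ge3$ so that
$\|g^{\pm1}\|<M/2$ on $\supp\nu^{(m)}$.

Let $\vep$ be given. The elements of $\supp\nu^{(m)}$ preserve $E$, so this set
has a compact neighborhood $K\subset G$ on which
\[
\|g^{\pm1}\|\le M/2,\qquad \|\pi g^{\pm1}|_E\|\le\vep,\qquad
\pi gv\ne0\ \text{ whenever }h(v)\ge\vep.
\]
By Hausdorff convergence, $\supp\nu_k^{(m)}\subset K$ for large $k$. For
$g\in K$ and $b\in[\vep,1]$,
\[
\|\pi g^{\pm1}v\|\le(M/2)\|\pi v\|+\vep\|v\|\le M|v|_b
\quad\text{and}\quad b\|g^{\pm1}v\|\le M|v|_b,
\]
which is (R1). The integrands in (R2) and (R3) are jointly continuous in
$g\in K$ and in $v$, which may be taken in a compact set of unit vectors. So
weak$^*$ convergence makes the integrals converge uniformly in $v$ as
$k\to\infty$. This gives (R2) and (R3).
\end{proof}

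From now on, $\mu\in\cP_c(G)$ is any measure satisfying (R1)--(R3) for some
$\Gamma\in\RR$, $M\ge3$ and $\rho,\vep\in(0,1)$. We set
\[
B=2\log M\qquad\text{and}\qquad\alpha=B^{-2}.
\]
By (R1) with $b=1$ and (R2) with $v\in E^\perp$, we have $\Gamma\le\log M$.

\subsection{Drift of the height}

\begin{lemma}\label{l_height}
Let $W$ be a subspace of $\RR^d$.
\begin{itemize}
\item[(a)] If $h(W)>M^2\vep$ then $M^{-2}\le h(gW)/h(W)\le M^2$ for all
$g\in\supp\mu$.
\item[(b)] If $\vep\le h(W)\le\rho$ then
$\int\log h(gW)\,d\mu(g)\ge\log h(W)+3$.
\item[(c)] If $M^2\vep<h(W)\le\rho$ then
$\int h(gW)^{-\alpha}\,d\mu(g)\le h(W)^{-\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
The number $\max\{h(W),\vep\}$ is the maximum of $|v|_\vep/|v|_1$ on
$W\setminus\{0\}$. By (R1), applying $g$ changes it by a factor between
$M^{-2}$ and $M^2$. This gives (a). For (b), take $v\in W$ with $h(v)=h(W)$,
use $h(gW)\ge h(gv)$, and subtract (R3) from (R2). For (c), let
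$X=\log(h(gW)/h(W))$. By (a) and (b), $|X|\le B$ and $\int X\,d\mu\ge3$. Since
$e^{-s}\le1-s+s^2$ for $|s|\le1$, we get
$\int e^{-\alpha X}\,d\mu\le1-3\alpha+\alpha^2B^2\le1$.
\end{proof}

\subsection{Separating a vector from a subspace}\label{ss_separation}
Let
\[
D_b(x,W)=\min_{w\in W}|x+w|_b.
\]
When $W$ is low, this distance grows at nearly the rate $\Gamma$, unless the
larger subspace $W+\RR x$ is low too.

\begin{lemma}\label{l_sep}
Let $b\le1$ and $a=b/M^2\ge\vep$. If $h(W)\le a$ and $x\notin W$ then
\[
\int\log\frac{D_b(gx,gW)}{D_b(x,W)}\,d\mu(g)
\ge\Gamma-1-B\,\one\{h(W+\RR x)<2b\}.
\]
\end{lemma}

\begin{proof}
By (R1), the integrand is always at least $-\log M\ge\Gamma-B$. So we may
suppose that $h(W+\RR x)\ge2b$. Let $y$ be the point of $x+W$ orthogonal to
$W$. Orthogonality gives $h(W+\RR x)\le h(W)+h(y)$. Hence $h(y)\ge b$, and so
\[
D_b(x,W)\le|y|_b=\|\pi y\|.
\]
Let $g\in\supp\mu$ and $w\in W$. Then $|w|_a=a\|w\|\le a\|y+w\|$. Using (R1)
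twice,
\[
\|\pi gw\|\le|gw|_a\le Ma\|y+w\|\le b\|g(y+w)\|.
\]
Therefore $\|\pi gy\|\le\|\pi g(y+w)\|+\|\pi gw\|\le2|g(y+w)|_b$. Minimizing
over $w$, we find that $D_b(gx,gW)\ge\|\pi gy\|/2$. Now (R2), applied to $y$,
shows that the integral is at least $\Gamma-\log2$.
\end{proof}

\section{Reduction to an occupation estimate}\label{s_reduction}

\subsection{The inductive statement}
Henceforth $g_1,g_2,\dots$ are independent with law $\mu$. For a vector $x$ and
a subspace $U$ we write $x_n=g_n\cdots g_1x$ and $U_n=g_n\cdots g_1U$; all
orbits are driven by the same matrices. Times are non-negative integers, and
stopping times refer to the $\sigma$-algebras $\cF_n$ generated by
$g_1,\dots,g_n$. If each $\Phi_n$ is bounded and $\cF_n$-measurable, and
$\sigma$ is a bounded stopping time, then
\begin{equation}\label{e_stop}
\EE(\Phi_\sigma-\Phi_0)=\EE\sum_{n<\sigma}\EE(\Phi_{n+1}-\Phi_n\mid\cF_n),
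\end{equation}
because $\{n<\sigma\}\in\cF_n$. Let $\Gr(r,d)$ be the set of $r$-dimensional
subspaces of $\RR^d$, and let
\[
\ell(t)=1+\log(1/t)\qquad\text{for }0<t\le1.
\]

\begin{theorem}\label{t_ind}
For each $1\le r\le d$ there are $C_r>0$ and $\vep_r>0$, depending only on $d$,
$r$, $M$ and $\rho$, such that if $\vep\le\vep_r$ then
\begin{equation}\label{e_ind}
\EE\,\#\{n<\sigma:h(U_n)<\beta\}
\le C_r\,\beta^\alpha\ell(\beta)\,\EE\sigma+C_r\,\ell(h(U))
\end{equation}
for every $U\in\Gr(r,d)$ with $h(U)\ge2\vep$, every $\beta\in[2M^2\vep,1]$ and
every bounded stopping time $\sigma$.
\end{theorem}

The case $r=d$ is trivial, since $h(\RR^d)=1$. In Section~\ref{s_step} we pass
from $r+1$ to $r$. Both there and in the proof of Theorem~\ref{t_B}, the
estimate is used only through the following consequence.

Let $0\le r<d$, and suppose that Theorem~\ref{t_ind} holds in dimension $r+1$.
Fix $a$ and $b$, depending only on $d$, $r$, $M$ and $\rho$, such that
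\begin{equation}\label{e_ab}
0<b\le\rho/2,\qquad BC_{r+1}(2b)^\alpha\ell(2b)\le1,\qquad a=b/M^2.
\end{equation}
The \emph{exit time} of a subspace $W$ is the stopping time, possibly infinite,
\[
\tau(W)=\inf\{n\ge0:h(W_n)>a\}.
\]

\begin{lemma}\label{l_growth}
In this setting, assume that $\vep\le\min\{\vep_{r+1},a\}$. Let
$W\in\Gr(r,d)$, let $x\notin W$ satisfy $h(x)\ge2\vep$, and let
$\sigma\le\tau(W)$ be a bounded stopping time. Then
\[
\EE\log\frac{D_b(x_\sigma,W_\sigma)}{D_b(x,W)}
\ge(\Gamma-2)\,\EE\sigma-BC_{r+1}\,\ell(h(x)).
\]
\end{lemma}

\begin{proof}
The subspace $Z=W+\RR x$ has dimension $r+1$, and $h(Z)\ge h(x)\ge2\vep$.
Lemma~\ref{l_sep} applies to $(x_n,W_n)$ for every $n<\sigma$. So,
by~\eqref{e_stop}, the left-hand side is at least
\[
(\Gamma-1)\,\EE\sigma-B\,\EE\,\#\{n<\sigma:h(Z_n)<2b\}.
\]
Apply \eqref{e_ind} to $Z$, with $\beta=2b\ge2M^2\vep$, and use~\eqref{e_ab}.
\end{proof}

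\subsection{Deduction of Theorem~\ref{t_B}}
Take $\gamma$, $m$, $M$ and $\rho$ as in Proposition~\ref{p_R}, and then $a$
and $b$ as in~\eqref{e_ab} for $r=0$. Put $\vep=\min\{\vep_1,a\}$. For all
large $k$, the measure $\mu=\nu_k^{(m)}$ satisfies (R1)--(R3). Apply
Lemma~\ref{l_growth} with $W=\{0\}$, a unit vector $x\in E^\perp$, and
$\sigma=n$. Here $\tau(W)=\infty$ and $h(x)=|x|_b=1$, so
\[
\EE\log\|g_n\cdots g_1\|\ge\EE\log|x_n|_b\ge(\Gamma-2)n-BC_1
\quad\text{for every }n.
\]
Hence $m\lambda_1(\nu_k)=\lambda_1(\mu)\ge m\gamma-2$ for all large $k$, and so
$\liminf_k\lambda_1(\nu_k)\ge\gamma-2/m$. Letting $m\to\infty$ and then
$\gamma\to\lambda_1(\nu)$, we obtain~\eqref{e_goal}. \qed

\begin{remark}\label{r_mass}
Let $\vep\le\min\{\vep_1,1/2\}$, and let $U$ be a line in $E^\perp$. Any
accumulation point $\eta$ of the averaged laws of $U_0,\dots,U_{n-1}$ is
$\mu$-stationary. By~\eqref{e_ind} with $\sigma=n$, it satisfies
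$\eta(\{h<\beta\})\le C_1\beta^\alpha\ell(\beta)$ for every
$\beta\in[2M^2\vep,1]$.
\end{remark}

\section{The step of the induction}\label{s_step}

Let $1\le r<d$, and suppose that Theorem~\ref{t_ind} holds in dimension $r+1$.
Take $a$ and $b$ as in~\eqref{e_ab}, with the corresponding exit time $\tau$.
Put $\vep_r=\min\{\vep_{r+1},a\}$ and assume that $\vep\le\vep_r$. The
constants
\[
C'=\log(2/b)+BC_{r+1},\qquad C''=2C'+2,\qquad C_r=(1+B)(M^2/a)^\alpha C''
\]
depend only on $d$, $r$, $M$ and $\rho$. The three subsections correspond to
the three moves described in the Introduction.

\subsection{One of two orbits exits}

\begin{lemma}\label{l_two}
Let $U,W\in\Gr(r,d)$ satisfy $h(U)=t\ge2\vep$ and $h(W)<t/2$. Then
\[
\EE\min\{\tau(U),\tau(W)\}\le C'\ell(t).
\]
\end{lemma}

\begin{proof}
Choose a unit vector $x\in U$ with $\|\pi x\|=t$, and let $w$ be its orthogonal
projection to $W$. Then $\|x-w\|\ge\|\pi x\|-\|\pi w\|\ge t/2$. Thus
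$x\notin W$ and $D_b(x,W)\ge bt/2$.

Fix $n$ and let $\sigma=\min\{\tau(U),\tau(W),n\}$. For $j<\sigma$ we have
$h(x_j)\le h(U_j)\le a\le\rho$. So (R3) and~\eqref{e_stop} give
\[
\EE\log D_b(x_\sigma,W_\sigma)\le\EE\log\|x_\sigma\|\le(\Gamma-3)\,\EE\sigma.
\]
On the other hand, Lemma~\ref{l_growth} gives
\[
\EE\log D_b(x_\sigma,W_\sigma)
\ge\log(bt/2)+(\Gamma-2)\,\EE\sigma-BC_{r+1}\,\ell(t).
\]
Comparing the two, and noting that $\log(2/b)\ge1$, we get
\[
\EE\sigma\le\log(2/b)+\log(1/t)+BC_{r+1}\,\ell(t)\le C'\ell(t).
\]
Let $n\to\infty$.
\end{proof}

\subsection{From two orbits to one}

\begin{proposition}\label{p_one}
Let $U\in\Gr(r,d)$ satisfy $h(U)=t\ge2\vep$. Then $\EE\tau(U)\le C''\ell(t)$.
\end{proposition}

\begin{proof}
Write $\tau=\tau(U)$. We first bound the number of times $p<\tau$ at which
Lemma~\ref{l_two} does not apply to the pair $(U,U_p)$:
\begin{equation}\label{e_shallow}
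\EE\,\#\{p<\tau:h(U_p)\ge t/2\}\le\ell(t).
\end{equation}
Let $\Phi_p=\log\max\{h(U_p),t/2\}$, so that $\Phi_0=\log t$ and $\Phi_p\le0$.
If $p<\tau$ and $h(U_p)\ge t/2$ then $\vep\le h(U_p)\le\rho$, and
Lemma~\ref{l_height}(b) gives $\EE(\Phi_{p+1}-\Phi_p\mid\cF_p)\ge3$. If
$h(U_p)<t/2$ then $\Phi_{p+1}\ge\Phi_p$. So \eqref{e_shallow} follows
from~\eqref{e_stop}, with $\sigma=\min\{\tau,n\}$ and $n\to\infty$.

Now fix $n$. For $0\le i\le n$, consider the event that a copy of $U$ released
at time $i$ has not exited by time $n$:
\[
S_i=\{h(g_j\cdots g_{i+1}U)\le a\ \text{ for all }i\le j\le n\},
\]
the product being empty when $j=i$. Let $N=\sum_{i=0}^n\one_{S_i}$. Since
$\PP(S_i)=\PP(\tau>n-i)$, the mean of $N$ is the finite number
\[
T=\sum_{p=0}^n\PP(\tau>p)=\EE\min\{\tau,n+1\}.
\]

To estimate the second moment, define
$f_q(W)=\PP(\tau(U)>q\text{ and }\tau(W)>q)$ for each (non-random)
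$W\in\Gr(r,d)$. By Lemma~\ref{l_two} and the definition of $T$,
\begin{equation}\label{e_f}
\sum_{q=0}^nf_q(W)\le
\begin{cases}
C'\ell(t)&\text{if }h(W)<t/2,\\
T&\text{in all cases.}
\end{cases}
\end{equation}
Let $i\le j$, and put $p=j-i$ and $q=n-j$. The event $S_i\cap S_j$ says that
the older copy survives until time $j$, when it is at $W=g_j\cdots g_{i+1}U$,
and that $W$ and $U$ then both survive the $q$ steps $g_{j+1},\dots,g_n$. Those
steps are independent of the earlier ones, so
\[
\PP(S_i\cap S_j)=\EE\big[\one_{\{\tau>p\}}\,f_q(U_p)\big].
\]
The pair $(p,q)$ determines $(i,j)$. Summing, and then using \eqref{e_f}
and~\eqref{e_shallow},
\begin{align*}
T^2\le\EE N^2
&\le2\,\EE\sum_{p=0}^n\one_{\{\tau>p\}}\sum_{q=0}^nf_q(U_p)\\
&\le2C'\ell(t)\,T+2T\,\EE\,\#\{p<\tau:h(U_p)\ge t/2\}
\le C''\ell(t)\,T.
\end{align*}
Hence $\EE\min\{\tau,n+1\}=T\le C''\ell(t)$. Let $n\to\infty$.
\end{proof}

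\subsection{Excursions and conclusion}
We now prove~\eqref{e_ind} in dimension $r$. If $\beta\ge a/M^2$ then
$C_r\beta^\alpha\ell(\beta)\ge1$ and there is nothing to prove. So suppose that
$2M^2\vep\le\beta<a/M^2$.

\begin{lemma}\label{l_exc}
If $V\in\Gr(r,d)$ and $h(V)\ge a/M^2$ then
\[
\EE\,\#\{n<\tau(V):h(V_n)<\beta\}\le C_r\,\beta^\alpha\ell(\beta).
\]
\end{lemma}

\begin{proof}
Let $\kappa=\inf\{n\ge0:h(V_n)\notin[\beta,a]\}$. The count vanishes unless
$\kappa<\tau(V)$. In that case $h(V_\kappa)<\beta$, and the count is at most
$\tau(V)-\kappa$. By Lemma~\ref{l_height}(c), the sequence
$h(V_{\min\{n,\kappa\}})^{-\alpha}$ is a positive supermartingale. So Markov's
inequality gives
\[
\PP(\kappa<\tau(V))\le\beta^\alpha h(V)^{-\alpha}\le(M^2/a)^\alpha\beta^\alpha.
\]
On this event $\kappa\ge1$, and so $h(V_\kappa)\ge\beta/M^2\ge2\vep$ by
Lemma~\ref{l_height}(a). Thus Proposition~\ref{p_one} applies to $V_\kappa$. By
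the strong Markov property, on the same event
\[
\EE(\tau(V)-\kappa\mid\cF_\kappa)\le C''\ell(\beta/M^2)\le(1+B)\,C''\ell(\beta).
\]
The product of these two bounds is $C_r\beta^\alpha\ell(\beta)$.
\end{proof}

Let $U$ and $\sigma$ be as in Theorem~\ref{t_ind}, and consider the times
$n<\sigma$ with $h(U_n)<\beta$. By Proposition~\ref{p_one}, the expected number
of them that precede $\tau(U)$ is at most $C_r\ell(h(U))$. Assign each of the
others to the last $j<n$ such that $h(U_j)>a$.

A given $j$ receives something only on the event
$\{j<\sigma,\ h(U_j)>a\}$, which belongs to $\cF_j$. On that event,
$V=U_{j+1}$ has height at least $a/M^2$, by Lemma~\ref{l_height}(a). The times
assigned to $j$ are visits below height $\beta$ that the orbit of $V$ under
$g_{j+2},g_{j+3},\dots$ makes before its exit. Conditioning on $\cF_{j+1}$ and
using Lemma~\ref{l_exc}, we see that their expected number is at most
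\[
C_r\,\beta^\alpha\ell(\beta)\,\PP(j<\sigma).
\]
Since $\sum_{j\ge0}\PP(j<\sigma)=\EE\sigma$, summing over $j$
gives~\eqref{e_ind}. This proves Theorem~\ref{t_ind}, and with it
Theorems~\ref{t_A} and~\ref{t_B}. \qed

\end{document}
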